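\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\newcommand\kk{\mathbf{k}}
\newcommand\K{\mathbb{K}}
\newcommand\cO{\mathcal{O}}
\newcommand\cC{\mathcal{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\cE{\mathcal{E}}
\newcommand\cK{\mathcal{K}}
\newcommand\fm{\mathfrak{m}}
\newcommand\perf{\mathrm{perf}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Very free rational curves]{Very free rational curves on Frobenius split varieties}
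\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A variety is called \emph{separably rationally connected} if it contains a very free rational curve. We prove that a smooth projective globally $F$-regular variety is separably rationally connected if and only if it has no global differential forms of positive degree, or equivalently no non-trivial purely inseparable crepant cover. This holds in all dimensions and positive characteristics, and settles the smooth case of an expectation of Jovinelly, Lehmann and Riedl. In particular, every smooth $F$-split Fano complete intersection is separably rationally connected. As an application, the complement of a smooth $F$-split hypersurface of degree $d\le n$ in $\P^n$ is separably $\A^1$-uniruled, and it is separably $\A^1$-connected exactly when $p\nmid d$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

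The ground field $\kk$ is algebraically closed, and its characteristic $p$ is positive.

\subsection{Very free curves and inseparable covers}

A rational curve $f\colon\P^1\to X$ in a smooth projective variety is \emph{very free} if $f^*T_X$ is ample, and $X$ is \emph{separably rationally connected} if such a curve exists. A smooth Fano variety need not have this property \cite{WW}. A natural class in which to look for it is that of \emph{globally $F$-regular} varieties, for which $\cO_X\to F^e_*\cO_X(D)$ splits for every effective divisor $D$ and some $e>0$. Such varieties are \emph{$F$-split}, meaning that $\cO_X\to F_*\cO_X$ splits. For smooth Fano varieties the two notions agree.

Chen and Contreras \cite{CC} showed that all $\A^1$-curves in the complement of a strange rational plane curve of degree $p$ lift to one purely inseparable cover, and that this explains the failure of separable $\A^1$-connectedness. We show that on a smooth globally $F$-regular variety, a cover of this kind is the only obstruction to very free curves. A finite cover $Y\to X$ by a normal variety is \emph{crepant} if $K_{Y/X}\sim0$.

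\begin{thm}\label{thm:main}
For a smooth projective globally $F$-regular variety $X$, the following are equivalent:
\begin{enumerate}
\item $X$ is separably rationally connected.
\item $H^0(X,\Omega^i_X)=0$ for all $i>0$.
\item $X$ has no non-trivial purely inseparable crepant cover.
\end{enumerate}
\end{thm}

The closest earlier work is that of Jovinelly, Lehmann and Riedl \cite{JLR}. They prove that projective globally $F$-regular varieties are rationally chain connected. They also prove that (3) is equivalent to the absence of pluridifferential forms, and to the existence of a very free curve of \emph{some} genus. They expect that the genus can be taken to be zero, and Theorem~\ref{thm:main} confirms this for smooth $X$. We deduce it in Section~\ref{ss:proofs} from the following.

\begin{thm}\label{thm:split}
Let $X$ be a smooth projective $F$-split variety which is rationally chain connected and has no non-trivial purely inseparable crepant cover. Then $X$ is separably rationally connected.
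\end{thm}

\begin{remark}
Lehmann and Tanimoto conjecture that every smooth globally $F$-regular Fano variety is separably rationally connected \cite[Conjecture 3.7]{LT}. By Theorem~\ref{thm:main}, this is equivalent to the vanishing in (2). We do not know whether (2) always holds, and we do not treat singular $X$.
\end{remark}

\subsection{Complete intersections}

The vanishing is available in the following cases.

\begin{corollary}\label{cor:ci}
Let $X$ be a smooth complete intersection of ample divisors in $\P^n$, in a smooth projective toric variety, or in a flag variety with reduced stabilizer. If $X$ is Fano and $F$-split, then it is separably rationally connected.
\end{corollary}

By Fedder's criterion, a smooth hypersurface $(G=0)\subset\P^n$ is $F$-split iff $G^{p-1}\notin(x_0^p,\dots,x_n^p)$. Separable rational connectedness was known for general Fano complete intersections in $\P^n$ \cite{CZ14,Ti}, and for smooth Fano hypersurfaces of degree less than $p$ and index at least two \cite{STZ}; see \cite{BMR} for further cases. Corollary~\ref{cor:ci} puts no bound on $p$ or on the index. It does not settle the question for hypersurfaces that are not $F$-split.

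\subsection{$\A^1$-connectedness}

Yi Zhu observed that $(\P^n,\Delta)$ is not separably $\A^1$-connected if $\Delta$ is smooth of degree divisible by $p$, see \cite[Section 1.2]{CC}. For $F$-split Fano boundaries the converse holds.

\begin{corollary}\label{cor:A1}
Let $\Delta\subset\P^n$ be a smooth $F$-split hypersurface of degree $d\le n$, with $n\geq 2$. Then $(\P^n,\Delta)$ is separably $\A^1$-uniruled. It is separably $\A^1$-connected iff $p\nmid d$.
\end{corollary}

The conic in characteristic two is treated in \cite{CC}, and general $\Delta$ with $p\nmid d$ in \cite{CZ14}.

\subsection{Obstructed curves}

The spaces of rational curves on $X$ may a priori be nowhere reduced, so we work with their dimensions instead of their tangent spaces. In Section~\ref{sec:covering} the splitting shows that covering families have the expected dimension and can be glued. All of them lift to a purely inseparable cover $Y$ of the generic fiber of a rational map $X\dashrightarrow B$; the construction of $Y$ follows an idea of Shen \cite{Sh}. In Section~\ref{sec:discs} we approximate formal discs in $Y$ by rational curves, using Newton's lemma in the manner of Drinfeld \cite{Dr}. Section~\ref{sec:descend} deduces that $B$ is a point and that $Y\to X$ is crepant.

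Section~\ref{sec:splitting} replaces generic smoothness by an argument of Grauert--M\"ulich type. If attaching further curves no longer improves the splitting type, then the destabilizing subspace at a point depends only on a bounded jet of the curve. This gives a tensor field on $X$ which contradicts the slope estimates of \cite{JLR}.

\section{Covering curves}\label{sec:covering}

Until Section~\ref{ss:proofs}, $X$ is smooth, projective, $F$-split and rationally chain connected, of dimension $n>0$. Points and curves are defined over an algebraically closed extension $\K$ of $\kk$, which we enlarge freely. A point of a variety is \emph{generic} if it lies over the generic point. We write $V=\K[[\tau]]$, with maximal ideal $\fm$, and replace $V$ by finite extensions when needed.

A non-constant $f\colon\P^1\to X$ is a \emph{covering curve} if it passes through a generic point. It is \emph{general} if moreover it is a generic point of a component of $\Mor(\P^1,X)$. We put $\deg f=-K_X\cdot f$.

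\subsection{Pulling back top forms}

The next lemma extends the effectivity of $K_{Y/X}$ for finite covers \cite[Lemma 3.1]{JLR}. See \cite{PZ} for a related use of splittings.

\begin{lemma}\label{lem:pullback}
Let $f\colon U\to X$ be a dominant morphism from a smooth variety of dimension $N$, and let $\cK=\ker df$. There is a non-zero map
\[
\xi\colon f^*\omega_X\longrightarrow\omega_U\otimes\textstyle\bigwedge^{N-n}T_U
\]
which generically takes values in $\omega_U\otimes\bigwedge^{N-n}\cK$. The same rational section $\xi$ serves for all smooth birational models of $U$ over $X$.
\end{lemma}
\begin{proof}
Put $E=\kk(X)$ and $L=\kk(U)$. Choose $q=p^r>1$ such that $L'=LE'$ is separable over $E'=E^{1/q}$. Let $X'$ and $\rho\colon U'\to U$ be the normalizations of $X$ in $E'$ and of $U$ in $L'$, and let $f'\colon U'\to X'$ be the induced map. The dual of a splitting sends a local section $\eta$ of $\omega_X$, $\cO_X$-linearly, to a section $\eta'$ of $\omega_{X'}$ with trace $\eta$. Define $\xi(\eta)\in\mathcal{H}om(\Omega_U^{N-n},\omega_U)$ by
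\[
\xi(\eta)(\beta)=\Tr_\rho(\rho^*\beta\wedge f'^*\eta').
\]
Since $\rho^*f^*da=0$ for $a\in\cO_X$, it takes values where claimed.

Choose $w=(w_1,\dots,w_{N-n})$ in $L$ forming a separating transcendence basis of $L'/E'$, and let $L^s$ be the separable closure of $E(w)$ in $L$. Then $L'=L^s\otimes_{E(w)}E'(w)$. Take $g\in L^s$ of trace $1$ over $E(w)$, and $\beta=g\,dw_1\wedge\dots\wedge dw_{N-n}$. Computed through $E'(w)$, the trace of $\beta\wedge\eta'$ down to $E(w)$ is $dw_1\wedge\dots\wedge dw_{N-n}\wedge\eta$. By transitivity of the trace, $\xi\ne0$.
\end{proof}

\begin{proposition}\label{prop:expected}
A component $M$ of $\Mor(\P^1,X)$ containing a covering curve $f$ has dimension $\deg f+n$.
\end{proposition}
\begin{proof}
The lower bound is standard. Put $D=\dim M$, apply Lemma~\ref{lem:pullback} to the product of $\P^1$ with the smooth locus of $M_{\mathrm{red}}$, and restrict to a general $\P^1$. There $T_U=\cO^{D}\oplus\cO(2)$. The sheaf $\cK\cap\cO^D$ has no sections, as the tangent space of $M_{\mathrm{red}}$ injects into $H^0(f^*T_X)$. So line subsheaves of $\bigwedge^{D+1-n}\cK$ have degree at most $2-(D-n)$. The map $\xi$ gives one of degree $2-\deg f$.
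\end{proof}

\subsection{Smoothing combs}

Let $\kk(B)\subset\kk(X)$ be the field of functions which are constant along every covering curve. It is algebraically closed in $\kk(X)$. Let $\kk'$ be its algebraic closure, and let $P\subset X_{\kk'}$ be the closure of the reduced geometric generic fiber of $X\dashrightarrow B$. Put $m=\dim P>0$. Each covering curve lies in $P$ for a suitable embedding $\kk'\subset\K$. For $P$ and its covers, the words generic, covering and general refer to the ground field $\kk'$. Thus a general curve $f$ in $P$ has transcendence degree $\deg f+m$.

Given distinct $z_i\in\kk$, let $\cC\to\A^1_s$ be the blowup of $\P^1_z\times\A^1_s$ at the points $(z_i,0)$. Its special fiber consists of a \emph{handle} with coordinate $z$, and \emph{teeth} with coordinates $\zeta=s/(z-z_i)$, attached at $\zeta=0$. A \emph{comb} is a map from this fiber which sends the nodes to generic points. The handle may be constant. A \emph{smoothing} is an extension of the comb to $\cC_V$, for some $0\neq s\in\fm$. We also call its generic fiber a smoothing.

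\begin{lemma}\label{lem:smoothing}
Every comb in $P$ has a smoothing which is a general curve.
\end{lemma}
\begin{proof}
Let $d$ be the total degree. All components of $\cH=\Mor_{\A^1}(\cC,X)$ through the comb have dimension at least $d+n+1$ \cite[II.1.7]{Ko}. By Proposition~\ref{prop:expected}, the curves $T$ with a given generic value at $0$ form a family of dimension $\deg T$. So the fiber $s=0$ has dimension $d+n$ at the comb, and these components dominate $\A^1$. Near the comb they map to $B$, and we pass to the fiber over $\kk'$.
\end{proof}

\begin{lemma}\label{lem:sweep}
The curves of some fixed degree through a generic point sweep out a dense subset of $P$.
\end{lemma}
\begin{proof}
For a covering curve $f$, consider the locus in $P\times P$ of $(f(t),f(t'))$, with $t,t'$ independent variables. By Lemma~\ref{lem:smoothing} any two such loci lie in a third, so there is a largest one, $\Sigma$. The same lemma shows that $\Sigma_x=\Sigma_{x'}$ when $x,x'$ are generic points of $P$ on one covering curve. The Chow coordinates of $\Sigma_x$ are therefore constant along covering curves. So are their conjugates over $\kk(X)$, hence they are algebraic over $\kk(B)$. Thus $\Sigma_x$ is defined over $\kk'$. It contains $x$, so it is $P$.
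\end{proof}

Let $f$ be a smoothing with teeth $T_i$, and let $y$ be a rational function on the target. Near the $i$-th node,
\begin{equation}\label{eq:split}
y\circ f=y_i^-+y_i^+,\qquad y_i^-\in\zeta V[[\zeta]],\quad y_i^+\in V[[z-z_i]].
\end{equation}
Here $y_i^-$ is the sum of the polar parts of $y\circ f$ at the poles specializing to $z_i$, and it reduces to $y\circ T_i-y(T_i(0))$. The series $y_i^+$ reduces to the expansion of $y$ along the handle. If the handle is constant then $y\circ f=c+\sum_iy_i^-$ with $c\in V$. Hence, with $v_i=(y\circ T_i)'(0)$,
\begin{equation}\label{eq:ghost}
y\circ f\equiv c+s\sum_i\frac{v_i}{z-z_i}\pmod{s\fm},
\end{equation}
and the same formula without its $i$-th term holds for $y_i^+$.

\subsection{The cover $Y\to P$}

Consider the field of all $h\in\kk'(P)^{\perf}$ such that $h\circ f\in\K(z)$ for every covering curve $f$. It is finite over $\kk'(P)$. Indeed, let $Y_1$ be the normalization of $P$ in a finite subextension, let $A$ be ample on $P$, and let $e$ be the $A$-degree of the curves in Lemma~\ref{lem:sweep}. Their lifts pass through one smooth point and sweep out $Y_1$. A non-zero section of $jA$ on $Y_1$ thus vanishes there to order at most $je$. Letting $j$ grow gives $\deg(Y_1/P)\cdot A^m\le e^m$.

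Let $Y$ be the normalization of $P$ in this field. By Galois descent it is defined over $\kk(B)^{\perf}$. Covering curves, combs and smoothings lift uniquely to $Y$. By construction, a function on $Y$ with zero derivative along all covering curves is a $p$-th power.

\begin{proposition}\label{prop:span}
At a generic point $x\in Y$, the tangent vectors of general curves span $T_xY$.
\end{proposition}
\begin{proof}
Let $r$ be the dimension of their span. By specialization the span contains the tangent vectors of all covering curves through $x$. Choose \'etale coordinates $y_1,\dots,y_m$ in which it has a basis
\[
\partial_j=\partial/\partial y_j+\sum_{i>r}a_{ij}\,\partial/\partial y_i\quad(j\le r),\qquad a_{ij}\in\kk'(Y)^{\perf}.
\]
Along any covering curve, $g'=\sum_j(\partial_jg)\,y_j'$ for all $g\in\kk'(Y)$. Attach to a constant handle many copies of $r$ curves with independent tangent vectors, each rescaled by a new variable. By \eqref{eq:ghost}, at a point other than the $z_i$ the Taylor coefficients of $y_1,\dots,y_r$ of orders $1,\dots,p$ along the smoothing are algebraically independent over $\kk'(Y)$. So a polynomial identity in these coefficients which holds on all covering curves holds formally.

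Let $q$ be the least power of $p$ with all $a_{ij}^q\in\kk'(Y)$, and suppose $q>1$. Differentiating $(y_i')^q=\sum_ja_{ij}^q(y_j')^q$ gives $\sum_{j,k}\partial_k(a_{ij}^q)\,y_k'(y_j')^q=0$. Hence all $\partial_k(a_{ij}^q)$ vanish and the $a_{ij}^q$ are $p$-th powers in $\kk'(Y)$, a contradiction. So the $\partial_j$ are derivations of $\kk'(Y)$.

Since $(d/dt)^p=0$, the operator $(\partial_t+\sum_j\eta_j'(t)\partial_j)^p$ kills $\kk'(Y)$ at $t=0$, for arbitrary polynomials $\eta_j$. Taking only $\eta_1=t$ gives $\partial_1^p=0$. Taking $\eta_1=\lambda t$ and $\eta_2=\mu t^{p-1}$, the coefficient of $\lambda\mu$ is $(p-2)!\,[\partial_1,\partial_2]$. Thus the $\partial_j$ commute and have zero $p$-th powers. If $r<m$ they kill a function which is not a $p$-th power, again a contradiction.
\end{proof}

\section{Transplanting discs}\label{sec:discs}

\subsection{Coordinates}\label{ss:coordinates}

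Write $\kk'(Y)=\kk'(y,u)$ with $y=(y_1,\dots,y_m)$, subject to an irreducible equation $\Phi(y,u)=0$ with $\Phi_u\ne0$. Choose a very ample divisor $\Xi$ and a multiple $\delta$ of $\Phi_u$ such that $Y\smallsetminus\Xi=(\Phi=0,\ \delta\ne0)$, and such that $y,u,1/\delta,1/\Phi_u$ are sections of $\cO(\Xi)$. We may make $\Xi$ contain any given divisor.

We make these choices over a finite purely inseparable extension $\kk(B')$ of $\kk(B)$, over which $Y\to P$ is defined. Here $B'$ is smooth and affine, and $\Phi$ spreads out to a family $\Phi_b$, $b\in B'$. Denote by $b_0\in B'(\kk')$ the generic point.

Newton's lemma gives a constant $c_0$ with the following property. Let $R$ be a ring complete with respect to a non-zero-divisor $Q$. Let $(y,u)$ be a zero of $\Phi_b$ such that $y,u,1/\Phi_u$ and the coefficients of $\Phi_b$ lie in $Q^{-1}R$. If $y$ and the coefficients are changed by multiples of $Q^M$ with $M>2c_0$, then a unique change of $u$ by a multiple of $Q^{M-c_0}$ restores the equation. If $b=b_0$ throughout and $1/\delta\in Q^{-1}R$, then all sections of $\cO(\Xi)$ change by multiples of $Q^{M-c_0}$. In that case the new solution is a morphism to $Y$ wherever the old one is, and the two agree modulo $Q^{M-c_0}$. We fix an integer $a\gg c_0$.

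\subsection{Counting jets}

\begin{lemma}\label{lem:lower}
Let $f$ be a smoothing of a comb with a general tooth $T$ at $z_i$. Let $S$ be a finite set of points of the generic fiber which specialize to $z_i$, containing all such points of $f^{-1}\Xi$. Choose integers $N_t>0$, and put $w=\sum_{t\in S}N_t$. Suppose that the coefficients of orders $1,\dots,w-1$ in the reduction of $y_i^+$, or of $(y_i^+-y_i^+(z_i))/s$ if the handle is constant, are algebraically independent over $\kk'(T)$. Then
\[
\trdeg_{\kk'}\big(t,\ y\circ f\bmod(z-t)^{N_t}\big)_{t\in S}\ \ge\ \deg T+mw .
\]
\end{lemma}
\begin{proof}
These Laurent jets determine $y_i^-$ and the remainder of $y_i^+$ modulo $\prod(z-t)^{N_t}$. Adjoin $s$ to the field they generate, and restrict the valuation of $V$ to it. The residue field contains the coefficients of $y\circ T$, of transcendence degree $\deg T+m$, and $m(w-1)$ further independent elements. The valuation is non-trivial, so the field has transcendence degree at least $\deg T+mw+1$.
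\end{proof}

The opposite bound is a form of the change of variables formula of Denef and Loeser \cite{DL}.

\begin{lemma}\label{lem:upper}
Let $Z$ be a smooth $\kk'$-variety of dimension $m$, with rational functions $y$ which are \'etale coordinates outside a divisor $\Xi$. Let $\gamma$ be an arc not contained in $\Xi$, and let $j$ be the order along $\gamma$ of the section $dy=dy_1\wedge\dots\wedge dy_m$ of $\omega_Z$. Suppose that the $l$-jet of $\gamma$ lies in a closed subset of codimension $c$ in the jet space $J_lZ$. Then
\[
\trdeg_{\kk'}(y\circ\gamma\bmod z^N)\le mN-j-c
\]
for all $N$ above a bound depending only on $Z$, $y$, $l$ and $\ord_\gamma\Xi$.
\end{lemma}
\begin{proof}
Choose $l'\ge l$ so that the $l'$-jet determines $\ord_\gamma\Xi$ and $j$. The arcs whose $l'$-jet is general in the locus of that of $\gamma$ form a cylinder of codimension at least $c$. Use \'etale coordinates $x$ on $Z$ near $\gamma(0)$. For large $N$, Taylor's formula shows that adding an element of $z^N(\partial y/\partial x)^{-1}\K[[z]]^m$ to such an arc changes neither its $l'$-jet nor $y\bmod z^N$. This lattice has codimension $mN-j$ in $\K[[z]]^m$. Now count the dimensions of fibers in a jet space of high order.
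\end{proof}

\subsection{Tight curves}

Let $H$ be a covering curve in $Y$ with $H(0),H(\infty)\notin\Xi$. For $t\in H^{-1}\Xi$, put
\[
N_t=a\cdot\ord_tH^*\Xi,\qquad d_t(H)=\trdeg_{\kk'}\big(t,\ y\circ H\bmod(z-t)^{N_t}\big)-mN_t .
\]
We call $H$ \emph{tight} if $\sum_td_t(H)\ge\deg H$.

Suppose a point $t$ splits into points $t'$ under generization. Their data determine the monic equation $Q$ of that part of the pullback of $\Xi$, as well as $Qy\bmod Q^{a+1}$. These specialize to the data at $t$, so $\sum d_{t'}\ge d_t$. In particular, tightness passes to generizations.

We call a general curve \emph{$l$-general} if its $l$-jet at $0$ is generic. Lemma~\ref{lem:lower} and the previous paragraph give:

\begin{lemma}\label{lem:stay-tight}
Let $T$ be a general curve, and let $H$ be tight and $l$-general with $l\ge a\,\Xi\cdot T$. Suppose that $H(0)=T(0)$, and that $H$ and $T$ are algebraically independent over this point. Then any general curve smoothing $H\cup T$ is tight and $l$-general. \qed
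\end{lemma}

\begin{proposition}\label{prop:tight}
For every $N$ there is a tight curve $H$, congruent modulo $z^N$ to a constant generic point, such that
\begin{equation}\label{eq:flat}
\dim_H\{H'\mid H'\equiv H\bmod z^N\}\le\deg H-m(N-1).
\end{equation}
Its numbers $N_t$ are bounded independently of $N$. Any general curve specializing to $H$ is tight and $(N-1)$-general.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:span}, fix $m$ general curves through a generic point $x$ with independent tangent vectors. Let $w$ be $a$ times their largest $\Xi$-degree. To the constant handle $x$, attach at points $z_i\ne0$ many independent conjugates of each over $\overline{\kk'(x)}$. Rescale the $i$-th tooth by $\lambda_i$, so that the sum in \eqref{eq:ghost} becomes $\sum\lambda_iv_i/(z-z_i)$.

With enough teeth, for each $i$ the $\lambda_j$ with $j\ne i$ can give $\sum_{j\ne i}\lambda_jv_j/(z-z_j)$ any $N$-jet at $0$ together with any $w$-jet at $z_i$. This is clear when all conjugates coincide, and it is an open condition. Choose $\lambda$ generic subject to the vanishing at $0$ of the coefficients of orders $1,\dots,N-1$ of the full sum. Then every tooth satisfies the hypothesis of Lemma~\ref{lem:lower}.

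Let $d$ be the degree of this comb. Consider the components of $\Mor_{\A^1}(\cC,Y)$ through it which dominate $\A^1$. They have dimension $d+m+1$. On them, the Taylor coefficients of $y\circ f$ at $0$ of orders $1,\dots,N-1$ are divisible by $s$. By \eqref{eq:ghost}, the $m(N-1)$ quotients have independent differentials along the orbit of the torus rescaling the teeth. They therefore cut the fiber $s=0$ in codimension $m(N-1)$. So near the comb their zero locus has pure dimension $d+m+1-m(N-1)$, and each of its components dominates $\A^1$.

Let $H$ be the smoothing given by the generic point of one such component. Fixing $s$ and $H(0)$ gives \eqref{eq:flat}. Every point of $H^{-1}\Xi$ specializes to a tooth. Hence $N_t\le w$, and $H$ is tight by Lemma~\ref{lem:lower}. The last statement follows from \eqref{eq:flat} by counting dimensions.
\end{proof}

Note that \eqref{eq:flat} also holds for every $(N-1)$-general curve.

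\subsection{Discs}

A \emph{disc} consists of:
\begin{enumerate}
\item a monic $Q\in V[z]$ which reduces to a power of $z$;
\item a rational map $b(z)$ to $B'$, with poles only at zeros of $Q$, which reduces to the constant $b_0$;
\item a zero $(y,u)$ of $\Phi_b$ which reduces to an arc in $Y\smallsetminus\Xi$, such that $y,u,1/\Phi_u$ and the coefficients of $\Phi_b$ lie in $Q^{-1}V[[z]]$.
\end{enumerate}
It is \emph{vertical} if $b=b_0$. For example, a smoothing defines a vertical disc around a tooth at $0$.

\begin{proposition}\label{prop:transplant}
Consider a disc and an integer $M\ge a$, and put $N=M\deg Q>0$. Let $H$ be a tight curve which satisfies \eqref{eq:flat} and agrees modulo $z^N$ with the reduction of the disc. Suppose that $b$ is a function of $z^q$, where $q$ is a power of $p$ which is at least every $N_t$. Then $\Phi_b$ has a zero $(\tilde y,\tilde u)$ in rational functions of $z$ over $\operatorname{Frac}V$, which reduces to $H$ and satisfies
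\[
\tilde y\equiv y\bmod Q^M,\qquad\tilde u\equiv u\bmod Q^{M-c_0}.
\]
If the disc is vertical, this is a morphism from $\P^1_V$ to $Y$ away from the point $z=0$ of the special fiber.
\end{proposition}
\begin{proof}
For $t\in H^{-1}\Xi$, let $y_t$ be the Laurent polynomial $y\circ H\bmod(z-t)^{N_t}$, and let $u_t$ be the root given by Newton's lemma. Let $C_t$ be a $\kk$-variety whose function field is generated by $b_0$, $t$ and the coefficients of $y_t$ and $u_t$. Those of $u_t$ lie in a finite extension of the field of the others, so $\dim C_t=\dim B+d_t(H)+mN_t$. From now on $b_t,t,y_t,u_t$ denote the universal data on $C_t$.

Let $A$ be the completed local ring of $\Spec V\times\A^m\times\prod_tC_t$ at the point given by $y(H(\infty))$ and the data of $H$. It contains each field $\kk(C_t)$. Let $\tilde y$ be the sum of the coordinate of $\A^m$, the polar part of the disc's $y$, and the polar parts of the $y_t$. Let $\bar A$ be the quotient of $A$ by the equations
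\[
b(t)=b_t,\qquad\tilde y\equiv y_t\bmod(z-t)^{N_t},\qquad\tilde y\equiv y\bmod Q^M .
\]
There are $\sum_t(\dim B+mN_t)+mN$ equations. By tightness,
\[
\dim\bar A\ge1+\deg H-m(N-1).
\]

The hypothesis on $b$ gives $b(z)\equiv b_t\bmod(z-t)^{N_t}$. So Newton's lemma provides roots $\tilde u$ of $\Phi_b(\tilde y,\cdot)$ over $\bar A((z-t))$ and over $\bar A[[z]][1/Q]$, with bounded poles. Away from $0$ and the points $t$ the equation is \'etale along $H$, and $u\circ H$ lifts uniquely over every Artinian quotient of $\bar A$. By uniqueness these roots are compatible. Hence they come from one rational function $\tilde u$.

Newton's lemma also shows that over $\bar A/\fm\bar A$, the pair $(\tilde y,\tilde u)$ is a family of morphisms to $Y$ deforming $H$ and congruent to $H$ modulo $z^N$. Each member determines its parameters up to finitely many choices. By \eqref{eq:flat}, $\dim\bar A/\fm\bar A<\dim\bar A$. So $\bar A$ has a local $V$-homomorphism to a finite extension of $V$, which gives the required zero. The last statement is again Newton's lemma at the points $t$.
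\end{proof}

\begin{lemma}\label{lem:disc}
Let $e$ be a point of a birational model $Y'$ of $Y$. There is a vertical disc whose reduction is a constant generic point, and whose generic fiber takes the value $e\in Y'$ at $z=0$. It is defined over $L[[\tau]]$ for a subfield $L\subset\K$ finitely generated over $\kk$.
\end{lemma}
\begin{proof}
Embed $Y$ by $\Xi$, and let $x$ be a generic point. By Lemma~\ref{lem:sweep} there is an algebraic arc $\gamma(w)$ in $Y'$ with $\gamma(0)=e$, whose generic point is joined to $x$ by a curve $\sum_{j=0}^dg_j(w)t^j$ over $\K((w))$. Here the vector $g_0$ represents $\gamma$, and $g_d$ is a constant vector representing $x$. Let $\rho$ bound the pole orders of the $g_j$. For $\Lambda>\rho$, the vector
\[
z^\rho\sum_{j=0}^d\tau^{\Lambda(d-j)}z^{\Lambda j}g_j(\tau z)
\]
has entries in $V[[z]]$, satisfies the equations of $Y$, and reduces to $z^{\rho+\Lambda d}g_d$. By Weierstrass preparation it is a disc. For large $\Lambda$ its generic fiber agrees with $\gamma(\tau z)$ to high order at $z=0$.
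\end{proof}

Apply Proposition~\ref{prop:transplant} to this disc, with $Q(0)=0$, with $M$ large, and with $H$ from Proposition~\ref{prop:tight}. We obtain:

\begin{corollary}\label{cor:every-point}
Every point of $Y$ lies on a covering curve. \qed
\end{corollary}

\section{Descending back to $X$}\label{sec:descend}

\subsection{The base locus}

\begin{lemma}\label{lem:base-locus}
Every $h\in\kk(B)$ is regular on $X$ along $P$.
\end{lemma}
\begin{proof}
Write $h=g_1/g_0$, where $(g_0=g_1=0)$ has codimension at least two in $X$. On $P$ the function $h$ is constant. If the statement fails, this locus therefore meets $P$ in a divisor. Let $e$ be a generic point of one of its components. By Corollary~\ref{cor:every-point} there is a covering curve $T$ with $T(0)=e$.

Let $\cC$ have one tooth, at $0$, and consider the point $(T,T)$ of $\cH=\Mor_{\A^1}(\cC,X)$. Put $D=2\deg T+n+1$. Locally $\cH$ is cut out in a smooth scheme of some dimension $D+r$ by $r$ equations. By Grothendieck's theorem \cite[XIII, 2.1]{SGA2}, its germ at $(T,T)$ cannot be disconnected by a closed subset of dimension at most $D-2$.

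Some component through $(T,T)$ dominates $\A^1$, because of the maps $T(z+s/z)$. On the special fiber of such a component, both curves lie over the same point of $B$. On the other hand $\trdeg_\kk\kk(e)\le n-2$, while $\trdeg_\kk\kk'(e)=n-1$. So the second copy of $T$ can be moved to other fibers keeping $T(0)=e$. Hence some component through $(T,T)$ lies in $s=0$. Its dimension is at least $D$, so by Proposition~\ref{prop:expected} the node is never generic on it.

Let $(T_1,T_2)$ be a generization of $(T,T)$ lying on components of both kinds. Both curves lie in $P$, and the node $e'$ is a generic point of the same divisor as $e$. The covering curves in $P$ sending $0$ to this divisor form a family of dimension at most $\deg T+m-1$. Hence
\[
\trdeg_\kk(T_1,T_2)\le\trdeg_\kk\kk'(e')+2\deg T=D-2 .
\]
This contradicts the connectedness.
\end{proof}

\subsection{Horizontal curves}

\begin{proposition}\label{prop:B-point}
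$B$ is a point.
\end{proposition}
\begin{proof}
Suppose not. It suffices to construct a disc with non-constant $b$ whose reduction is a constant generic point. Indeed, substitute $z^q$ for $z$, with $q$ above the bound in Proposition~\ref{prop:tight}. Then Proposition~\ref{prop:transplant} gives a covering curve in $X$ which is not contracted in $B$, contrary to the definition of $B$.

\smallskip\noindent
{\bf Step 1: A horizontal curve in a smooth model.}
By rational chain connectedness some rational curve $\Gamma$ meets $P$ without lying in it. By Lemma~\ref{lem:base-locus}, its image in $B$ is non-constant and contains a generic point. Let $Z\subset X$ be the smallest $\kk$-subvariety containing $\Gamma$. It dominates $B$, and $Z\ne X$. The exceptional divisor of the blowup of $Z$ is generically a projective bundle over $Z$, so $\Gamma$ lifts to a rational curve through a generic point of that divisor.

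The valuation of this divisor extends to the form of $Y$ over the perfect field $\kk(B)^{\perf}$, with purely inseparable residue extension. Its valuation ring is the local ring of a smooth model. So we may choose the coordinates of Section~\ref{ss:coordinates} such that it defines a divisor $E$ in the $\kk$-variety $(\Phi_b=0,\ \Phi_u\ne0)\subset B'\times\A^{m+1}$. After composing with a power of Frobenius and translating, $\Gamma(\zeta)$ is a rational map to $E$ with $e=\Gamma(0)$ generic in $E$. We embed $\kk'$ in $\K$ so that $e$ lies over $b_0$.

\smallskip\noindent
{\bf Step 2: Moving a vertical disc along $\Gamma$.}
Take the disc over $L[[\tau]]$ given by Lemma~\ref{lem:disc} for $e$, with $\kk(E)\subset L$. As $y,u,1/\Phi_u$ are regular at $e$, we may assume $Q(0)\ne0$. For large $r$ the field $L\cdot\kk(E)^{1/p^r}$ is separable over $\kk(E)^{1/p^r}$. So after composing $\Gamma$ with another Frobenius, $\Gamma^*\colon\kk(E)\to\K[[\zeta]]$ extends to a map $L\to\K[[\zeta]]$ lifting the inclusion $L\subset\K$.

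Apply this map to the coefficients of the disc, replace $z$ by $z^\Lambda$, and put $\zeta=s/z$ with $s=\tau^2$. Write $\Gamma(s/z)=(b,y'',u'')$. We get a zero $(y',u')$ of $\Phi_b$ on the annulus $|s|<|z|<1$, with $y',u',1/\Phi_u$ in $Q'^{-1}V[[z,s/z]]$, where $Q'$ is the image of $Q$. On the smaller annulus $|s|<|z|\le|\tau|$, it differs from $(y'',u'')$ by at most $|\tau|^{\Lambda-C}$. Here $C$ denotes constants independent of $\Lambda\gg0$.

\smallskip\noindent
{\bf Step 3: Patching.}
Let $\Pi\in V[z]$ be the product of the monic polynomial with the same zeros as $Q'$ on the larger annulus, and a fixed monic polynomial clearing the poles of $b,y'',u'',1/\Phi_u$ and the coefficients of $\Phi_b$ along $\Gamma(s/z)$. The product of the zeros of $Q'$ has absolute value $|Q(0)|$, so $|\Pi|\ge|\tau|^C$ on the smaller annulus. Split $(y'-y'')/\Pi^a=A_-+A_+$ there into negative and non-negative powers of $z$. Then $A_-$ on $|z|>|s|$ and $A_+$ on $|z|\le|\tau|$ are bounded by $|\tau|^{\Lambda-C}$. The function
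\[
y=y'-\Pi^aA_-=y''+\Pi^aA_+
\]
is meromorphic on $|z|<1$. For large $\Lambda$, Newton's lemma corrects $u'$ on $|s|<|z|<1$ and $u''$ on $|z|\le|\tau|$ to roots of $\Phi_b(y,\cdot)$. On the overlap both are close to the simple root $u''$, so they agree. This is the required disc, since its reduction is that of the vertical one.
\end{proof}

\subsection{The cover is crepant}

We now have $\kk'=\kk$, $m=n$, and a finite purely inseparable cover $\pi\colon Y\to X$.

\begin{proposition}\label{prop:crepant}
The cover $\pi$ is crepant.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:pullback} gives a non-zero section $\xi$ of $\omega_Y\otimes\pi^*\omega_X^{-1}$ which is regular on every smooth model over $Y$. Suppose that it vanishes on a prime divisor $E\subset Y$. Choose $\Xi$ to contain all its zeros. Then $\theta=dy/\xi$ is a rational section of the line bundle $\pi^*\omega_X$, with divisor supported in $\Xi$.

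We claim that for a covering curve $f$ and $t\in f^{-1}\Xi$,
\begin{equation}\label{eq:local-bound}
d_t(f)\le-\ord_tf^*\theta,
\end{equation}
with strict inequality if $f(t)$ is generic in $E$. Replace the coefficients of $y\circ f$ at $t$ of order at least $N_t$ by independent variables. For $a$ large, Newton's lemma gives an arc $\gamma$ with the same center and the same order of $\theta$. The number $\kappa=\trdeg(y\circ\gamma\bmod z^N)-nN$ does not depend on $N\ge N_t$, and $d_t(f)\le\kappa+1$.

The valuation $\ord_\gamma$ is divisorial, by the argument of \cite{ELM}. Namely, blow up its center repeatedly, starting from the projective space with affine coordinates $y$. Each non-trivial blowup raises $\ord_\gamma dy$, which is at most $-\kappa$ by Lemma~\ref{lem:upper}. So $\gamma$ lifts to a smooth model over $Y$, with center on a divisor. Lemma~\ref{lem:upper} there gives $\kappa+1\le-\ord_\gamma\theta-\ord_\gamma\xi$. This proves the claim.

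By Corollary~\ref{cor:every-point} and generization, some general curve $T$ passes through a generic point of $E$. Attach $T$ to an independent $l$-general handle with $l\gg0$, and let $f$ be a smoothing. Sum \eqref{eq:local-bound} over the points specializing to $T$. One of them maps to a generic point of $E$, so $\sum d_t(f)<\deg T$. This contradicts Lemma~\ref{lem:lower}.
\end{proof}

\section{The splitting type of a general curve}\label{sec:splitting}

Let $X$ be as in Theorem~\ref{thm:split}. By Proposition~\ref{prop:crepant}, $Y=X$.

\subsection{Slopes}

We recall from \cite[Lemma 2.7 and Section 3]{JLR} the following facts on a projective $F$-split variety with a nef curve class $\beta$.
\begin{enumerate}
\item[(a)] Frobenius pullbacks and reflexive tensor products of $\beta$-semistable sheaves are $\beta$-semistable.
\item[(b)] The minimal slope $\mu(\beta)$ of $T_X$ is non-negative.
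\item[(c)] Each term $\mathcal F$ of the Harder--Narasimhan filtration of $T_X$ is a $p$-closed foliation. The associated purely inseparable cover $g\colon X'\to X$ has effective $K_{X'/X}$, and $pK_{X'/X}=(p-1)g^*c_1(T_X/\mathcal F)$.
\end{enumerate}

\begin{lemma}\label{lem:positive}
Some covering curve has a class $\beta$ with $\mu(\beta)>0$.
\end{lemma}
\begin{proof}
Take finitely many classes of covering curves with the same span as all such classes. By Lemma~\ref{lem:smoothing}, their sum $\beta$ is the class of a covering curve. By Corollary~\ref{cor:every-point}, it is positive on every prime divisor. If $\mu(\beta)=0$, the kernel of the last Harder--Narasimhan quotient gives by (c) a non-trivial cover with $K_{X'/X}$ effective of degree zero. This cover is crepant.
\end{proof}

Fix $0<\varepsilon\le1$ such that the set $\mathcal U$ of general curves $R$ with $\mu([R])>\varepsilon\deg R$ is non-empty.

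\subsection{The effect of one tooth}\label{ss:tooth}

For a vector bundle $\cE$ on $X$ and a rational curve $R$, let $\nu(R,\cE)$ be the largest degree of a line subbundle of $R^*\cE$. Let $f$ be a smoothing of a comb $R\cup T$ with its tooth at $0$. Then $f$ is a morphism on the regular surface $\P^1_V$ minus one point, and $f^*\cE$ extends to a vector bundle on $\P^1_V$. Its special fiber $\cE_f$ agrees with $R^*\cE$ away from $0$.

\begin{lemma}\label{lem:lattice}
As meromorphic sections of $R^*\cE$, local sections of $\cE_f$ have poles of order at most $\nu(T,\cE)$. In particular, $\nu(f,\cE)\le\nu(R,\cE)+\nu(T,\cE)$.
\end{lemma}
\begin{proof}
Lift the section to $V[[z]]$. In a frame of $\cE$ near the image of the node, it is a series $\sum_{j\in\mathbb Z}a_jz^j=\sum_ja_js^j\zeta^{-j}$ with $|a_j|\le1$ and $|a_js^j|$ bounded. A pole of order $i$ gives $|a_{-i}|=1$, so the largest $|a_js^j|$ occur only for $j\le-i$. After scaling, the section thus reduces to a non-zero section of $T^*\cE$ which is regular away from the node and has order at least $i$ there. So $i\le\nu(T,\cE)$. The second statement follows by semicontinuity.
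\end{proof}

Put $\vartheta=\frac12\nu(T,\bigwedge^2\cE)$. By the lemma for $\bigwedge^2\cE$, sections of $\cE_f$ with poles of order greater than $\vartheta$ have proportional leading coefficients. If there are such sections, they define a line $\ell(f)\subset\cE_{R(0)}$.

Let $Q$ be the monic equation of the part of $f^*\Xi$ specializing to $T$.

\begin{lemma}\label{lem:determinacy}
There is an integer $k$, depending only on $T$ and $\cE$, with the following property. If a smoothing $\tilde f$ of a comb $R'\cup T$ agrees with $f$ modulo $Q^k$ over $V[[z]]$, then $\ell(\tilde f)=\ell(f)$.
\end{lemma}
\begin{proof}
On the base change of $\cC_V$ to $V[[z]]$, the ideal $\mathfrak a=(z,s)$ is invertible and contains $Q$. The quotient $\mathfrak a^j/\mathfrak a^{j+1}$ is $\cO(j)$ on $\P^1_{V/s}$. Choose $k>0$ with $H^1(T^*\mathcal{E}nd(\cE)(j))=0$ for $j\ge k$. By the theorem on formal functions, the identification of $f^*\cE$ and $\tilde f^*\cE$ modulo $\mathfrak a^k$ lifts to an isomorphism over $V[[z]]$. It identifies $\cE_f$ with $\cE_{\tilde f}$ near $0$, and it is the identity on $\cE_{R(0)}$.
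\end{proof}

\subsection{The destabilizing line}

\begin{proof}[Proof of Theorem \ref{thm:split}]
For a rational curve $R$, write $R^*\Omega_X=\bigoplus\cO(\lambda_i)$ with $\lambda_1\ge\dots\ge\lambda_n$. Put
\[
\nu_j(R)=\lambda_1+\dots+\lambda_j=\nu(R,\Omega_X^j)\ge-\deg R .
\]
Suppose that no curve is very free, so that always $\lambda_1\ge0$.

\smallskip\noindent
{\bf Step 1: A nearly optimal tooth.}
Put $\kappa=\varepsilon/(2n^2)$ and $\eta=\kappa/5$. Choose $T\in\mathcal U$ for which $\sum_j\nu_j(T)/\deg T$ is within $\eta$ of its infimum on $\mathcal U$, and put $d=\deg T$. For $T$ we have $\lambda_1\ge0$ and $\lambda_n\le-d/n$. So there is a first index $c$ with $\lambda_c-\lambda_{c+1}\ge\kappa d$. Take $\cE=\Omega_X^c$ in Section~\ref{ss:tooth}. Then
\begin{equation}\label{eq:T}
\nu_c(T)\ge-\varepsilon d/2,\qquad\vartheta\le\nu_c(T)-\kappa d/2 .
\end{equation}
With $k$ as in Lemma~\ref{lem:determinacy}, put $M=k+a$ and $l=M\,\Xi\cdot T-1$.

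By Proposition~\ref{prop:tight}, choose a tight $l'$-general curve $R_0$, with $l'$ large in terms of $T$ and $l$. Given $R_i$, consider the components of $\cH$ containing a comb whose handle and tooth are conjugates of $R_i$ and $T$ over $\kk$. Let $R_{i+1}$ be the general curve of such a component with the least $\nu_c$. For dimension reasons, it also smooths a comb whose handle and tooth are independent over the node. By Lemma~\ref{lem:stay-tight}, all $R_i$ are tight and $l'$-general.

By Lemma~\ref{lem:lattice}, $\nu_j(R_i)\le i\nu_j(T)+O(1)$ for all $j$. Since $\mu$ is superadditive, $R_i\in\mathcal U$ for large $i$. The choice of $T$ then gives
\begin{equation}\label{eq:growth}
\nu_c(R_i)\ge i\,(\nu_c(T)-\eta d)-O(1).
\end{equation}
Hence the gap $\lambda_c-\lambda_{c+1}=2\nu_c-\nu_{c-1}-\nu_{c+1}$ of $R_i$ tends to infinity. Call $i$ \emph{good} if this gap exceeds $\nu_c(T)-\vartheta$, and if $\nu_c(R_{i+1})>\nu_c(R_i)+\vartheta$. By \eqref{eq:T} and \eqref{eq:growth}, infinitely many $i$ are good.

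\smallskip\noindent
{\bf Step 2: The line depends only on the $l$-jet.}
Let $R$ be a conjugate of $R_i$ with $i$ good, and let $\alpha_R\subset R^*\cE$ be the unique line subbundle of degree $\nu_c(R)$. Let $f$ be any smoothing of $R\cup T$. By the minimality of $R_{i+1}$ and semicontinuity, $\cE_f$ has a line subbundle of degree greater than $\nu_c(R)+\vartheta$. By Lemma~\ref{lem:lattice} and the size of the gap, it agrees with $\alpha_R$ away from $0$. So its generator at $0$ has a pole of order greater than $\vartheta$, and
\begin{equation}\label{eq:ell}
\ell(f)=\alpha_R(0).
\end{equation}

Let $R'$ be a conjugate of $R_{i'}$, with $i'$ good, which has the same $l$-jet at $0$ as $R$. Proposition~\ref{prop:transplant} transplants the disc of $f$ to $R'$. The result is a smoothing $\tilde f$ of $R'\cup T$ which agrees with $f$ modulo $Q^k$. Lemma~\ref{lem:determinacy} and \eqref{eq:ell} give $\alpha_{R'}(0)=\alpha_R(0)$.

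Thus $\alpha_R(0)$ is defined over the perfect closure of $\kk(J_lX)$, and it does not depend on the good index. For some $q=p^r$, its Frobenius pullback defines a saturated rank one subsheaf of $F^{r*}\cE$ on $J_lX$. As $J_lX\to X$ is a tower of affine bundles, this subsheaf is the pullback of a line bundle $L^{-1}$ on $X$. We obtain a section
\[
\sigma\in H^0(J_lX,F^{r*}\cE\otimes L)
\]
whose zero locus $Z$ has codimension at least two.

The direct image of $\cO_{J_lX}$ has an exhaustive filtration whose graded pieces are tensor products of symmetric powers of $\Omega_X$. So (a), applied to the class of $T$, gives
\begin{equation}\label{eq:L}
L\cdot T\ge q\,\mu([T])>q\varepsilon d .
\end{equation}

\smallskip\noindent
{\bf Step 3: New teeth do not meet $Z$.}
The Hasse derivatives in $z$ are regular on $\P^1$, so a curve $R$ has a jet lift $\P^1\to J_lX$. Let $\iota(R)$ be the length of the zero scheme of the pullback of $\sigma$. We claim that $\iota(R_{i+1})\le\iota(R_i)$. View $R_{i+1}$ as a smoothing $f$ of $R_i\cup T$, with independent handle and tooth. By semicontinuity, it suffices to exclude zeros which specialize to $z=0$.

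Suppose that $t_0$ is one. Let $S$ consist of $t_0$ and the points of $f^{-1}\Xi$ specializing to $T$. Apply Lemma~\ref{lem:upper} with codimension two at $t_0$ and one at the other points, and add one at each point for its position. Since $\sum_{t\in S}\ord_tf^*dy=-d$, we get
\[
\trdeg\big(t,\ y\circ f\bmod(z-t)^N\big)_{t\in S}\le nN|S|+d-1
\]
for an $N$ depending only on $T$ and $l$. As $l'$ is large, this contradicts Lemma~\ref{lem:lower}.

\smallskip\noindent
{\bf Step 4: Comparing degrees.}
For good $i$, the pullback of $\sigma$ generically spans $F^{r*}\alpha_{R_i}$, by Step 2 applied to translates of $R_i$. Hence
\[
q\,\nu_c(R_i)+L\cdot R_i=\iota(R_i)\le\iota(R_0).
\]
Divide by $i$, and let $i$ tend to infinity. By \eqref{eq:T} and \eqref{eq:growth},
\[
L\cdot T\le q\,(\varepsilon d/2+\eta d)<q\varepsilon d .
\]
This contradicts \eqref{eq:L}. So there is a very free curve over $\K$, and by openness there is one over $\kk$.
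\end{proof}

\subsection{The remaining statements}\label{ss:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Restricting forms to very free curves shows that (1) implies (2). By \cite[Theorem 1.1]{JLR}, $X$ is rationally chain connected, so (3) implies (1) by Theorem~\ref{thm:split}.

If (3) fails, then by \cite[Theorems 1.3 and 1.8]{JLR}, $T_X$ has a torsion-free quotient of rank $i>0$ with numerically trivial determinant $L$. Nef line bundles on $X$ have no higher cohomology \cite{Sm}. So $h^0(L)=\chi(L)=\chi(\cO_X)=1$, and $L$ is trivial. Hence $H^0(X,\Omega^i_X)\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ci}]
The ambient variety $W$ is $F$-split and rational. By \cite{Pe}, $H^j(W,\Omega_W^i\otimes A^{-1})=0$ for $A$ ample and $i+j<\dim W$. Let $0<i<\dim X$. By the conormal sequence and the Koszul complex, it suffices to show the vanishing of groups $H^{j+k}(W,\Omega^{i-j}_W\otimes A^{-1})$, where $k\le\operatorname{codim}X$, and $A$ is ample except that it is trivial for $j=k=0$. All of them vanish, so $H^0(X,\Omega^i_X)=0$. Also $H^0(X,\omega_X)=0$, and Theorem~\ref{thm:main} applies.
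\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:A1}]
We pass from the boundary to the complement as Chen and Zhu do \cite{CZ14,CZ19}. By Corollary~\ref{cor:ci} there is a very free curve $g\colon\P^1\to\Delta$. Degenerate $(\P^n,\Delta)$ to the normal bundle $N$ of $\Delta$ with its zero section. A section of $g^*N$ vanishing only at $\infty$ is an $\A^1$-curve in $(N,\Delta)$. Along it the log tangent bundle is the pullback of the Atiyah extension,
\[
0\to\cO\to\mathcal A\to g^*T_\Delta\to0 .
\]
So the curve is free, and deforms to a free $\A^1$-curve in $(\P^n,\Delta)$. This gives separable $\A^1$-uniruledness \cite{CZ19}.

The extension class maps to $\deg g^*N\in H^1(\omega_{\P^1})=\kk$. If this is non-zero then $\mathcal A$ is ample, and $(\P^n,\Delta)$ is separably $\A^1$-connected. For $p\nmid d$, it remains to choose $g$ of degree prime to $p$ in $\P^n$. This is clear for $n=2$. For $n\ge3$, $\Delta$ contains a line. Attaching enough very free curves to it and smoothing gives a very free curve \cite{GHS,dJS}, so the degrees of very free curves are not all divisible by $p$. The case $p\mid d$ is Zhu's observation.
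\end{proof}

\begin{thebibliography}{SGA2}

\bibitem[BMR]{BMR} R. Beheshti, S. Mukhopadhyay and E. Riedl, \emph{Separable rational connectedness and $k$-plane sections of hypersurfaces}, arXiv:2512.15903.

\bibitem[CC]{CC} Q. Chen and R. Contreras, \emph{Plane $\A^1$-curves on the complement of strange rational curves}, arXiv:2108.09024.

\bibitem[CZ14]{CZ14} Q. Chen and Y. Zhu, \emph{Very free curves on Fano complete intersections}, Algebr. Geom. \textbf{1} (2014).

\bibitem[CZ19]{CZ19} Q. Chen and Y. Zhu, \emph{$\A^1$-curves on log smooth varieties}, J. Reine Angew. Math. \textbf{756} (2019).

\bibitem[dJS]{dJS} A. J. de Jong and J. Starr, \emph{Every rationally connected variety over the function field of a curve has a rational point}, Amer. J. Math. \textbf{125} (2003).

\bibitem[DL]{DL} J. Denef and F. Loeser, \emph{Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. \textbf{135} (1999).

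\bibitem[Dr]{Dr} V. Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem[ELM]{ELM} L. Ein, R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Contact loci in arc spaces}, Compos. Math. \textbf{140} (2004).

\bibitem[GHS]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[JLR]{JLR} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Globally $F$-regular varieties are rationally chain connected}, arXiv:2611.25068.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[LT]{LT} B. Lehmann and S. Tanimoto, \emph{Geometric Manin's conjecture in characteristic $p$}, arXiv:2601.09227.

\bibitem[Pe]{Pe} A. Petrov, \emph{Decomposition of de Rham complex for quasi-$F$-split varieties}, arXiv:2502.13356.

\bibitem[PZ]{PZ} Zs. Patakfalvi and M. Zdanowicz, \emph{Ordinary varieties with trivial canonical bundle are not uniruled}, Math. Ann. \textbf{380} (2021).

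\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Sh]{Sh} M. Shen, \emph{Foliations and rational connectedness in positive characteristic}, J. Algebraic Geom. \textbf{19} (2010).

\bibitem[Sm]{Sm} K. E. Smith, \emph{Globally $F$-regular varieties: applications to vanishing theorems for quotients of Fano varieties}, Michigan Math. J. \textbf{48} (2000).

\bibitem[STZ]{STZ} J. Starr, Z. Tian and R. Zong, \emph{Weak approximation for Fano complete intersections in positive characteristic}, Ann. Inst. Fourier \textbf{72} (2022).

\bibitem[Ti]{Ti} Z. Tian, \emph{Separable rational connectedness and stability}, Contemp. Math. \textbf{654} (2015).

\bibitem[WW]{WW} J. Waldron and J. Witaszek, \emph{An irregular smooth Fano fourfold in positive characteristic}, arXiv:2609.29924.

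\end{thebibliography}

\end{document}
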